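\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\let\epsilon=\varepsilon
\let\phi=\varphi
\let\p\partial
\def\R{\mathbb R}
\def\D{\mathcal D}
\def\Hor{\mathcal H}
\def\ov{\overline}
\def\wt{\widetilde}
\def\wh{\widehat}
\newcommand{\diam}{\mathop{\mathrm{diam}}\nolimits}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{{\Alph{mainthm}}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\renewcommand{\thesubsection}{\arabic{subsection}}
\numberwithin{equation}{subsection}

\begin{document}

\title{Wave fronts, horofunctions, and the density problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\Sigma,g)$ be a closed Riemannian surface of negative Euler characteristic.
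The density problem of Kang and Knill asks whether the wave front issued from a point
becomes dense as time tends to infinity. We prove that it does for every metric $g$
and every source. We also show that the asymptotic formulas of Margulis for the number
of orbit points and for the area of balls in the universal cover hold for every metric
on $\Sigma$, with no assumption on curvature or conjugate points.
\end{abstract}

\maketitle

\subsection{Introduction}
The {\it wave front\/} of a point $p$ on a closed Riemannian surface $(\Sigma,g)$
at time $t$ is the closed curve
$$
W_t(p):v\longmapsto\exp_p(tv),\qquad v\in T_p\Sigma,\quad |v|=1.
$$
It {\it becomes dense\/} if, for each $\epsilon>0$, it is $\epsilon$-dense in $\Sigma$
at all sufficiently large times.

If $\pi_1(\Sigma)$ is infinite, then the front sweeps the whole surface during every time
interval of length $2\diam\Sigma$. Density at a single instant is a different matter,
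because the arrival times at some point might keep clustering near a discrete set.
Kang and Knill~\cite{KK} proved that fronts become dense on flat tori and on some related
flat surfaces, and they raised the question for general Riemannian metrics.
The problem is recorded, together with its billiard version, in Tabachnikov's contribution
to the list~\cite{List}. We solve it for all surfaces of negative Euler characteristic.
Throughout the paper, $h>0$ is the volume entropy of $g$, that is, the exponential growth
rate of the area of balls in the universal cover.

\begin{mainthm}[Density of Wave Fronts]
\label{thma}
Let $g$ be any Riemannian metric on a closed surface $\Sigma$ with $\chi(\Sigma)<0$.
For every $\epsilon>0$ there are $a,T>0$ such that, for all $p,q\in\Sigma$ and $t\ge T$,
the part of $W_t(p)$ in the $\epsilon$-ball about $q$ has length at least $ae^{ht}$.
In particular, every wave front becomes dense.
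\end{mainthm}

We deduce this from a counting theorem. Let $N_t(p,q)$ be the number of homotopy classes
of paths from $p$ to $q$ that contain a path of length at most~$t$. The shortest path
in each class is a geodesic.

\begin{mainthm}[Margulis Asymptotics]
\label{thmb}
Let $g$ be any Riemannian metric on a closed surface $\Sigma$ with $\chi(\Sigma)<0$.
There is a positive Lipschitz function $c$ on $\Sigma$ such that
$$
\lim_{t\to\infty}e^{-ht}N_t(p,q)=c(p)\,c(q)
$$
uniformly in $p,q\in\Sigma$. In particular, the gaps between consecutive lengths
of geodesics from $p$ to $q$ tend to zero.
\end{mainthm}

Integration over $q$ gives the area of large balls and their limit distribution.

\begin{mainthm}
\label{thmc}
In the setting of Theorem~\ref{thmb}, let $B_t$ be the ball of radius $t$ about a lift
of $p$ to the universal cover. Then, for every continuous function $\phi$ on $\Sigma$
with lift $\wt\phi$,
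$$
\lim_{t\to\infty}e^{-ht}\int_{B_t}\wt\phi\,dA=c(p)\int_\Sigma\phi\,c\,dA.
$$
\end{mainthm}

For negatively curved metrics, such formulas are due to Margulis~\cite{Ma}.
Orbit counting was extended to $\mathrm{CAT}(-1)$ spaces by Roblin~\cite{Ro}
and to rank one Hadamard spaces by Link~\cite{Li}. Beyond non-positive curvature,
Margulis-type formulas were obtained by Climenhaga, Knieper, and War~\cite{CKW}
and by Wu~\cite{Wu}. These works rest on the mixing of the geodesic flow,
and in the Riemannian case they all require the absence of conjugate points.
For an arbitrary metric, the best previous result that we know is Coornaert's
estimate~\cite{Co}, by which $e^{-ht}N_t(p,q)$ eventually lies between two positive
constants. That estimate holds equally for word metrics, whose values are integers,
so it cannot rule out gaps.

The proof of Theorem~\ref{thmb} does not use the geodesic flow. We regard the orbit points
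at distance about $t$ as a measure on the space of distance functions and identify its
limits as $t\to\infty$. The study of invariant measures on the space of horofunctions
follows Roblin~\cite{Ro}, and the use of density points in \S\ref{invariant}
goes back to Sullivan~\cite{Su}. Gaps are excluded by a strict form of Morse's observation
that crossing minimisers can be shortened~\cite{Mo}. In negative curvature, crossing was used
in a similar way by Dal'bo~\cite{Da}, and the link between cross-ratios and mixing was
developed by Babillot~\cite{Ba}. Lemma~\ref{regular} is a weak form of results
of Schr\"oder~\cite{Sch}; we include a short proof.

Some topological assumption is necessary in Theorem~\ref{thma}, since fronts on the round
sphere and projective plane are periodic. We make no claim about other metrics on surfaces
with $\chi\ge0$, about higher dimensions, or about billiards.

\smallskip
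\noindent
{\bf Contents of the paper.}
Horofunctions are recalled in \S\ref{horo}. The two geometric lemmas that depend
on the dimension are proved in \S\ref{planar}. The counting measures are introduced
in \S\ref{measures}, and the main rigidity statement occupies \S\ref{invariant}.
The theorems are proved in \S\S\ref{proofb}--\ref{proofac},
and \S\ref{optics} gives an optical interpretation.

\smallskip
\noindent
{\bf Conventions.}
The surface $\Sigma$ is connected but need not be orientable, and $g$ is smooth.
The length of a front is counted with multiplicity.
{\it Segments}, {\it rays}, and {\it lines\/} are unit speed geodesics that minimise
the distance between any two of their points. Measures on locally compact spaces
are Radon measures, and their convergence is tested on compactly supported
continuous functions.

\subsection{Horofunctions}
\label{horo}
Let $X$ be the universal cover of $\Sigma$, let $d$ be its distance,
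and let $\Gamma$ be the deck group. Fix $o\in X$. The space $X$ is bi-Lipschitz equivalent
to the hyperbolic plane. Hence it is Gromov hyperbolic, its compactification
$\ov X=X\cup\p X$ is a closed disc, and $\Gamma$ fixes no point of the circle~$\p X$.

The Gromov product $(x|y)=\frac12\bigl(d(o,x)+d(o,y)-d(x,y)\bigr)$ is extended
to $\ov X$ in the usual way. We use the following standard facts, in which $\delta$
is a sufficiently large constant (see~\cite[Chapter III.H]{BH}).
\begin{itemize}
\item[a)] $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ on $\ov X$, and for points of $X$,
$$
d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\,d(y,z)+d(x,w)\}+2\delta.
$$
\item[b)] A segment from $x$ to $y$ passes within $(x|y)+\delta$ of $o$.
Every point of $X$ lies within $\delta$ of a ray from~$o$.
\item[c)] If $x_n$ and $y_n$ converge in $\ov X$, then $(x_n|y_n)$ tends to infinity
when the two limits are the same point of $\p X$, and is bounded otherwise.
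\item[d)] Rays with the same endpoint stay at bounded distance. If segments or rays
converge to a ray, then their endpoints converge to its endpoint.
\end{itemize}

\begin{df}
Let $\D_0$ be the set of functions $d(z,\cdot)+s$ with $z\in X$ and $s\in\R$,
and let $\D$ be its closure under locally uniform convergence.
The elements of $\Hor=\D\setminus\D_0$ are called {\it horofunctions}.
\end{df}

All functions in $\D$ are $1$-Lipschitz, so the sets $\{u\in\D:|u(o)|\le R\}$ are compact.
The group $\Gamma$ acts on $\D$ by $\gamma u=u\circ\gamma^{-1}$.
This action commutes with the translations $\tau_su=u+s$.
The next lemma is standard (cf.~\cite{CP}).

\begin{lem}
\label{endpoint}
The map $d(z,\cdot)+s\mapsto z$ extends to a continuous equivariant map
$\pi:\D\to\ov X$, and $\Hor=\pi^{-1}(\p X)$. For $u\in\Hor$ and $x\in X$,
there is a ray $\sigma$ from $x$ to $\pi(u)$ with $u(\sigma(t))=u(x)-t$.
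\end{lem}

\begin{proof}
Let $d(z_n,\cdot)+s_n\to u$. If $z_n\to z\in X$, then $u\in\D_0$ and $z$ is its unique
minimum point. If $z_n\to\xi\in\p X$, then segments from $x$ to $z_n$ subconverge
to a ray $\sigma$ ending at $\xi$, along which $u$ decreases with unit speed.
In particular, $u\notin\D_0$.

Suppose that $u$ is also the limit of $d(z'_n,\cdot)+s'_n$ with $z'_n\to\xi'\ne\xi$.
Taking $x=o$, we get $u(\sigma(t))-u(o)=t-2\lim_n(\sigma(t)|z'_n)$,
which tends to $+\infty$ by~(c). This is a contradiction. So $\pi(u)=\lim z_n$
is well defined, and continuity follows by a diagonal argument.
\end{proof}

A ray as in Lemma~\ref{endpoint} will be called a {\it $u$-ray}. For $u,v\in\D$, put
$$
G(u,v)=\inf_X\,(u+v)\in[-\infty,\infty).
$$
This pairing is $\Gamma$-invariant. Since $v$ is $1$-Lipschitz,
\begin{equation}
\label{eval}
G\bigl(d(z,\cdot)+s,\,v\bigr)=v(z)+s.
\end{equation}

\begin{lem}
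\label{pairing}
The map $G:\D\times\D\to[-\infty,\infty)$ is continuous. It equals $-\infty$
if $\pi(u)=\pi(v)\in\p X$; in all other cases the infimum is attained.
Moreover, for all $x,y\in X$,
\begin{equation}
\label{fourpoint}
d(x,y)+G(u,v)\le\max\{u(x)+v(y),\,u(y)+v(x)\}+2\delta.
\end{equation}
\end{lem}

\begin{proof}
By a diagonal argument, it suffices to check continuity along sequences
$u_n\to u$, $v_n\to v$ from $\D_0$. Put $z_n=\pi(u_n)$ and $w_n=\pi(v_n)$. Then
$$
G(u_n,v_n)=u_n(o)+v_n(o)-2(z_n|w_n),
$$
and this value is attained at every point of a segment from $z_n$ to $w_n$.

If $\pi(u)=\pi(v)\in\p X$, then $G(u_n,v_n)\to-\infty$ by~(c).
A $u$-ray stays at bounded distance from a $v$-ray, so $G(u,v)=-\infty$ as well.
Otherwise, by (b) and~(c), the functions $u_n+v_n$ have minimum points in a fixed
compact ball. Any limit of these points minimises $u+v$, and $G(u_n,v_n)\to G(u,v)$.

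On $\D_0\times\D_0$, inequality~(\ref{fourpoint}) is the second inequality in~(a).
It extends to $\D\times\D$ by continuity.
\end{proof}

\begin{exm}
In the Poincar\'e disc with centre $o$, let $u$ and $v$ be the Busemann functions
of $\xi$ and $\eta$ that vanish at $o$. Then $G(u,v)=2\log\frac{|\xi-\eta|}{2}$.
Thus, Lemma~\ref{crossing} below generalises the fact that the cross-ratio of four
distinct points differs from~$1$.\qed
\end{exm}

\subsection{Two consequences of planarity}
\label{planar}
In the presence of conjugate points, a point at infinity may carry
essentially different horofunctions.

\begin{df}
A point $\xi\in\p X$ is {\it regular\/} if there is only one $u\in\Hor$
with $\pi(u)=\xi$ and $u(o)=0$. This horofunction is then denoted by $b_\xi$.
\end{df}

By compactness of $\{u\in\Hor:u(o)=0\}$, the irregular points form a $\sigma$-compact set,
and the map $\xi\mapsto b_\xi$ is continuous on the set of regular points.

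\begin{lem}
\label{regular}
If $\mu$ is a finite measure on $\p X$ without atoms,
then $\mu$-almost every point is regular.
\end{lem}

\begin{proof}
Let $E$ be the set of pairs $(x,\xi)$ such that there are at least two rays from $x$
to~$\xi$. The pairs joined by two rays making an angle of at least $1/j$ form a closed set,
so $E$ is Borel.

Fix $x$. Distinct rays from $x$ do not meet again. For each $\xi$ with $(x,\xi)\in E$,
choose two rays from $x$ to $\xi$. Together with $\xi$, they form a Jordan curve $J_\xi$
in the disc $\ov X$. It bounds a non-empty open set $D_\xi\subset X$ whose closure
meets $\p X$ only at $\xi$. If $\xi'\ne\xi$, then $J_{\xi'}\setminus\{x\}$ is connected,
misses $J_\xi$, and contains $\xi'$. Hence $J_{\xi'}$ misses $D_\xi$, and so $D_\xi$
is either contained in $D_{\xi'}$ or disjoint from it. The first case is impossible
because $\xi\notin\ov{D_{\xi'}}$. The sets $D_\xi$ are therefore pairwise disjoint,
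and there are only countably many of them.

By Fubini's theorem, $\mu$-almost every $\xi$ has the property that the ray from $x$
to $\xi$ is unique for almost every $x\in X$. A horofunction $u$ with $\pi(u)=\xi$
is differentiable almost everywhere. At a point $x$ of differentiability,
$\nabla u(x)=-\dot\sigma(0)$ for a $u$-ray $\sigma$ from $x$, because $|\nabla u(x)|\le1$.
Thus, any two horofunctions with endpoint $\xi$ have the same gradient almost everywhere.
Being Lipschitz, they differ by a constant.
\end{proof}

\begin{lem}
\label{crossing}
Let $b,b',u,u'\in\Hor$ have four distinct endpoints. Suppose that $\pi(u)$ and $\pi(u')$
lie in the same component of $\p X\setminus\{\pi(b),\pi(b')\}$. Then
$$
G(b',u)-G(b,u)\ne G(b',u')-G(b,u').
$$
\end{lem}

\begin{proof}
We begin with an observation. Let $x$ minimise the sum of two horofunctions $v$ and $w$,
and let $\rho$ and $\sigma$ be a $v$-ray and a $w$-ray from~$x$. Minimality and the Lipschitz
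condition give $w(\rho(t))=w(x)+t$ and $v(\sigma(t))=v(x)+t$.
In particular, $d(\rho(t),\sigma(t))\ge w(\rho(t))-w(\sigma(t))=2t$.
So the two rays form a line from $\pi(v)$ to $\pi(w)$, and $v+w=G(v,w)$ on this line.

Exchanging $u$ and $u'$ if necessary, we may assume that the pair $\pi(b),\pi(u')$
separates the pair $\pi(b'),\pi(u)$. The corresponding lines then meet at a point $x\in X$.
This point minimises both $b+u'$ and $b'+u$, whence
$$
G(b,u')+G(b',u)=(b+u)(x)+(b'+u')(x)\ge G(b,u)+G(b',u').
$$
Suppose that equality holds. Then $x$ also minimises $b+u$. Fix a $b$-ray from~$x$.
By the observation, it forms a line with a $u$-ray from $x$ and also with a $u'$-ray
from $x$. These two rays have the same initial velocity and therefore coincide.
Hence $\pi(u)=\pi(u')$, a contradiction.
\end{proof}

\subsection{Measures on the space of horofunctions}
\label{measures}
Fix a visual metric on $\p X$, comparable to $e^{-\alpha(\xi|\eta)}$ for some $\alpha>0$.
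Let $U(\xi,r)$ be the ball of radius $e^{-\alpha r}$ about $\xi$ in this metric.
A non-zero finite measure $\nu$ on $\p X$ is {\it quasiconformal of dimension $h$\/}
if each $\gamma_*\nu$, $\gamma\in\Gamma$, has a density with respect to $\nu$ whose value
at $\xi$ is within a uniform factor of $e^{-hb(\gamma o)}$. Here $b$ is any horofunction
with $\pi(b)=\xi$ and $b(o)=0$; any two of these differ by a uniformly bounded
function~\cite{CP}. We need the following case of Coornaert's results~\cite[\S7]{Co}.

\begin{thm}[Coornaert]
\label{coornaert}
There is $C>0$ such that
$$
C^{-1}e^{ht}\le\#\{\gamma\in\Gamma:d(o,\gamma o)\le t\}\le Ce^{ht}\qquad(t\ge0).
$$
If $\nu$ is quasiconformal of dimension $h$, then there is $C'>0$ such that
$$
C'^{-1}e^{-hr}\le\nu(U(\xi,r))\le C'e^{-hr}\qquad(\xi\in\p X,\ r\ge0).
$$
\end{thm}

For $q\in X$ and $t\in\R$, define a $\Gamma$-invariant measure on $\D$ by
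$$
m_t^q=e^{-ht}\sum_{\gamma\in\Gamma}\delta_{\,d(\gamma q,\cdot)-t}.
$$
Then $m^q_{t+s}=e^{-hs}(\tau_{-s})_*m^q_t$. By Theorem~\ref{coornaert},
\begin{equation}
\label{tail}
m_t^q\{u:u(o)\le R\}\le C_qe^{hR}\qquad\text{for all }t,R\in\R.
\end{equation}
So every sequence $m^q_{t_j}$ with $t_j\to\infty$ has a convergent subsequence.
We call the resulting measures {\it limit measures}. They are $\Gamma$-invariant
and are carried by~$\Hor$.

Let $\lambda$ be a limit point of the averages $\frac1T\int_0^Tm_t^o\,dt$ as $T\to\infty$.
It is also $\Gamma$-invariant and carried by $\Hor$. It is non-zero, because
Theorem~\ref{coornaert} gives $m_t^o\{|u(o)|\le R\}\ge1$ for a large fixed $R$
and all $t\ge0$. Averaging yields
\begin{equation}
\label{scaling}
\lambda(\tau_sA)=e^{hs}\lambda(A).
\end{equation}
Write $u=b+s$ with $b(o)=0$. Then (\ref{scaling}) means that
$d\lambda=d\wh\nu(b)\,e^{hs}ds$ for a finite measure $\wh\nu$. Put $\nu=\pi_*\wh\nu$.

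For $x\in X$, the image under $\pi$ of the restriction of $\lambda$ to $\{u(x)\le0\}$
is $h^{-1}\pi_*(e^{-hb(x)}\wh\nu)$. The invariance of $\lambda$ therefore gives
$\gamma_*\nu=\pi_*(e^{-hb(\gamma o)}\wh\nu)$, so $\nu$ is quasiconformal of dimension~$h$.
By Theorem~\ref{coornaert}, it is doubling, has full support, and has no atoms.
By Lemma~\ref{regular}, the measure $\lambda$ is carried by the functions $b_\xi+s$.
We use $(\xi,s)$ as coordinates, so that
$$
d\lambda=d\nu(\xi)\,e^{hs}ds.
$$
For $x\in X$, the image of $\lambda$ under the map $u\mapsto u(x)$ is
\begin{equation}
\label{marginal}
k(x)\,e^{hs}ds,\qquad\text{where}\quad k(x)=\int e^{-hb_\xi(x)}d\nu(\xi).
\end{equation}
The function $k$ is positive and $\Gamma$-invariant, and $\log k$ is $h$-Lipschitz.

\begin{lem}
\label{dominated}
For every limit measure $m$ there is $C>0$ such that
$$
m\{u:\pi(u)\in A,\ |u(o)-s|<1\}\le Ce^{hs}\nu(A)
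$$
for all Borel sets $A\subset\p X$ and all $s\in\R$.
\end{lem}

\begin{proof}
Let $m=\lim m^q_{t_j}$. The constants below do not depend on the sequence $t_j$.
Replacing $t_j$ by $t_j+s$, we may thus assume that $s=0$. We may also assume that $A$
is compact. Let $V'$ be an open neighbourhood of $A$ in $\p X$,
and let $V$ be an open neighbourhood of $A$ in $\ov X$ with $\ov V\cap\p X\subset V'$.

Consider the points $z\in\Gamma q\cap V$ with $|d(o,z)-t|<1$. For each of them,
let $\xi_z$ be the endpoint of a ray from $o$ passing within $\delta$ of $z$.
If $\eta\in U(\xi_z,t)$, then $(z|\eta)\ge t-\mathrm{const}$ by~(a).
This has two consequences. First, $z$ lies at bounded distance from the point at time $t$
on any ray from $o$ to $\eta$, so the balls $U(\xi_z,t)$ overlap with bounded multiplicity.
Second, all these balls lie in $V'$ when $t$ is large.

Each ball has measure at least $C'^{-1}e^{-ht}$. Hence, for large $t$,
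$$
m^q_t\{u:\pi(u)\in V,\ |u(o)|<1\}\le C\nu(V').
$$
The set on the left is open, so the bound passes to $m$. It remains to shrink $V'$ to~$A$.
\end{proof}

\subsection{Invariant functions}
\label{invariant}
The following proposition is the step that excludes gaps.

\begin{prop}
\label{rigidity}
Let $f(\xi,s)$ be a bounded Borel function that is Lipschitz in $s$, uniformly in $\xi$.
If $f$, regarded as a function on $\Hor$, is $\Gamma$-invariant $\lambda$-almost everywhere,
then it is constant $\lambda$-almost everywhere.
\end{prop}

\begin{proof}
Lebesgue's differentiation theorem holds for the doubling measure $\nu$,
see~\cite[Theorem~1.8]{He}. Apply it to $f(\cdot,s)$ for all rational $s$,
and then use the Lipschitz condition and dominated convergence.
We find that almost every $\xi_0$ has the following property.
If $F(s)=f(\xi_0,s)$, then for every $R$,
\begin{equation}
\label{lebesgue}
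\lim_{r\to\infty}e^{hr}\int_{\{\pi(u)\in U(\xi_0,r),\ |u(o)|\le R\}}
\bigl|f(u)-F(u(o))\bigr|\,d\lambda(u)=0.
\end{equation}
Fix such a point $\xi_0$. We shall magnify small neighbourhoods of it
and show that $F$ is constant.

Choose $\gamma_n\in\Gamma$ so that the points $\gamma_no$ tend to $\xi_0$
at bounded distance from a ray from~$o$. Put
$$
z_n=\gamma_n^{-1}o,\qquad r_n=d(o,z_n),\qquad w_n=d(z_n,\cdot)-r_n.
$$
After passing to a subsequence, $w_n$ converges to some $b\in\Hor$.
Define $T_nu=\gamma_nu-r_n$. By (\ref{eval}) and~(\ref{scaling}),
$$
(T_nu)(o)=G(w_n,u),\qquad \lambda(T_nA)=e^{-hr_n}\lambda(A).
$$

Let $K\subset\Hor$ be a compact set with $\pi(b)\notin\pi(K)$. By Lemma~\ref{pairing},
$G(w_n,u)$ converges uniformly on $K$ to the bounded function $G(b,u)$.
For $y\in X$ we have the identity $(\gamma_ny\,|\,\gamma_no)=r_n-(y|z_n)$.
Let $y$ tend to a point $\eta\in\pi(K)$. Since $z_n\to\pi(b)$, we obtain
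$(\gamma_n\eta\,|\,\gamma_no)\ge r_n-\mathrm{const}$, with a constant depending on~$K$.
We also have $(\gamma_no\,|\,\xi_0)\ge r_n-\mathrm{const}$. Hence, for some $R$
and all large~$n$,
$$
T_nK\subset\{u:\pi(u)\in U(\xi_0,r_n-R),\ |u(o)|\le R\}.
$$
By invariance, $f(T_nu)=f(u-r_n)$ almost everywhere. Therefore
$$
\int_K\bigl|f(u-r_n)-F(G(w_n,u))\bigr|\,d\lambda
=e^{hr_n}\int_{T_nK}\bigl|f(u)-F(u(o))\bigr|\,d\lambda,
$$
and the right-hand side tends to zero by~(\ref{lebesgue}).
The fibre of $\pi$ over $\pi(b)$ has measure zero and $f$ is bounded. It follows that
\begin{equation}
\label{blowup}
f\circ\tau_{-r_n}\longrightarrow F\bigl(G(b,\cdot)\bigr)
\quad\text{in }L^1_{\mathrm{loc}}(\lambda).
\end{equation}

The functions on the left of~(\ref{blowup}) are $\Gamma$-invariant, and so is their limit.
Choose $\gamma\in\Gamma$ that does not fix $\pi(b)$, and put $b'=\gamma b$.
Then $F(G(b',u))=F(G(b,u))$ for almost every $u$. By Fubini's theorem and the continuity
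of $F$, there is a set $\Omega\subset\p X\setminus\{\pi(b),\pi(b')\}$ of regular points,
of full $\nu$-measure, such that
$$
F\bigl(G(b',b_\xi)+s\bigr)=F\bigl(G(b,b_\xi)+s\bigr)
\qquad(\xi\in\Omega,\ s\in\R).
$$
In other words, the continuous function $\Delta(\xi)=G(b',b_\xi)-G(b,b_\xi)$ on $\Omega$
takes values in the group of periods of~$F$.

If $F$ is not constant, then this group is discrete and $\Delta$ is locally constant
on~$\Omega$. Since $\nu$ has full support and no atoms, $\Omega$ has no isolated points.
So $\Delta(\xi)=\Delta(\xi')$ for two distinct points of $\Omega$ in the same component
of $\p X\setminus\{\pi(b),\pi(b')\}$. This contradicts Lemma~\ref{crossing}.

Thus, $f(\xi_0,\cdot)$ is constant for almost every $\xi_0$.
Then $f\circ\tau_{-r_n}=f$ almost everywhere, and (\ref{blowup}) shows that $f$ is constant.
\end{proof}

\subsection{Proof of the Margulis asymptotics}
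\label{proofb}
We first determine the limit measures up to a factor, and then compute the factor.

\begin{lem}
\label{multiple}
Every limit measure $m$ is a multiple of $\lambda$.
\end{lem}

\begin{proof}
By Lemma~\ref{dominated}, the measure $m$ is carried by the functions $b_\xi+s$
and disintegrates as $\int m_\xi\,d\nu(\xi)$. Here the $m_\xi$ are measures on $\R$
with $m_\xi([j,j+1))\le Ce^{hj}$ for all integers $j$.
For a smooth compactly supported function $\phi\ge0$ on $\R$, the measure
$$
m^\phi=\int\phi(a)\,e^{-ha}(\tau_{-a})_*m\,da
$$
is $\Gamma$-invariant. Its density with respect to $\lambda$ is
$$
f(\xi,s)=\int\phi(r-s)\,e^{-hr}\,dm_\xi(r).
$$
This function is bounded and uniformly Lipschitz in $s$. It is $\Gamma$-invariant
almost everywhere because $m^\phi$ and $\lambda$ are invariant.
By Proposition~\ref{rigidity}, $m^\phi$ is a multiple of~$\lambda$.
Now let $\phi$ run through an approximate identity.
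\end{proof}

\begin{prop}
\label{convergence}
There is $\kappa>0$ such that $m_t^q\to\kappa\,k(q)\,\lambda$ as $t\to\infty$,
for every $q\in X$.
\end{prop}

\begin{proof}
We construct a test function whose integral against $m_t^q$ does not depend on~$t$.
Let $\psi\ge0$ be a non-zero continuous function on $\R$ supported in $[0,1]$,
and set $\psi(-\infty)=0$. Let $\theta\ge0$ be a continuous compactly supported function
equal to $1$ on $[-R,R]$, where $R=1+\diam\Sigma$. For $u,v\in\D$, put
$$
S(u,v)=\sum_{x\in\Gamma o}\theta(u(x))\,\theta(v(x)),\qquad
P(u,v)=\frac{\psi(G(u,v))\,\theta(u(o))\,\theta(v(o))}{\max\{S(u,v),1\}},
$$
with $P=0$ where $G=-\infty$. Inequality~(\ref{fourpoint}) with $y=o$ shows that the sum
defining $S$ is locally finite on $\{G>-\infty\}$. Hence $P$ is continuous and compactly
supported on $\D\times\D$. Since $S$ and $G$ are $\Gamma$-invariant,
\begin{equation}
\label{partition}
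\sum_{\gamma\in\Gamma}P(\gamma u,\gamma v)=\psi(G(u,v))\quad\text{whenever }S(u,v)\ge1.
\end{equation}

Let $u_t=d(q,\cdot)-t$ with $t\ge0$, and let $v\in\Hor$.
By~(\ref{eval}), $G(u_t,v)=v(q)-t$. Suppose that this number lies in $[0,1]$.
At the point at time $t$ on a $v$-ray from $q$, we have $u_t=0$ and $0\le v\le1$.
Some point of $\Gamma o$ lies within $\diam\Sigma$ of it, so $S(u_t,v)\ge1$.
If instead $G(u_t,v)\notin[0,1]$, then both sides of~(\ref{partition}) vanish.
Using the invariance of $\lambda$ and then~(\ref{marginal}), we get
\begin{align*}
\iint P\,dm_t^q\,d\lambda
&=e^{-ht}\int\sum_{\gamma\in\Gamma}P(\gamma u_t,\gamma v)\,d\lambda(v)\\
&=e^{-ht}\int\psi(v(q)-t)\,d\lambda(v)=k(q)\int\psi(s)e^{hs}ds.
\end{align*}

By Lemma~\ref{multiple}, any limit of $m^q_{t_j}$ has the form $\beta\lambda$.
Passing to the limit in the last formula gives
$$
\beta\iint P\,d\lambda\,d\lambda=k(q)\int\psi(s)e^{hs}ds>0.
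$$
Thus $\beta=\kappa\,k(q)$, where $\kappa>0$ depends neither on $q$ nor on the sequence~$t_j$.
\end{proof}

We can now prove Theorem~\ref{thmb}. Denote lifts of $p,q\in\Sigma$ to $X$ by the same
letters. Then $N_t(p,q)=\#\{\gamma:d(p,\gamma q)\le t\}$, that is,
$$
e^{-ht}N_t(p,q)=m_t^q\{u:u(p)\le0\}.
$$
The set $\{-R\le u(p)\le0\}$ is compact and its boundary has $\lambda$-measure zero.
By Proposition~\ref{convergence} and~(\ref{marginal}), its $m_t^q$-measure tends to
$\kappa\,k(p)k(q)\int_{-R}^0e^{hs}ds$. By~(\ref{tail}), the set $\{u(p)<-R\}$ has
$m_t^q$-measure $O(e^{-hR})$ uniformly in $t$. Letting $R\to\infty$, we obtain the required
limit with $c=\sqrt{\kappa/h}\;k$.

If $d(p,p')+d(q,q')\le\epsilon$, then
$N_{t-\epsilon}(p,q)\le N_t(p',q')\le N_{t+\epsilon}(p,q)$.
Since $\Sigma$ is compact and $c$ is continuous, the convergence is uniform.
Consequently, for every $\epsilon>0$,
\begin{equation}
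\label{window}
e^{-ht}\bigl(N_{t+\epsilon}(p,q)-N_t(p,q)\bigr)\longrightarrow
(e^{h\epsilon}-1)\,c(p)c(q)>0
\end{equation}
uniformly in $p$ and $q$. This proves the statement about gaps.\qed

\subsection{Proofs of Theorems~\ref{thma} and~\ref{thmc}}
\label{proofac}
Let $\epsilon>0$ be so small that closed $2\epsilon$-balls about distinct points
of any $\Gamma$-orbit are disjoint. By~(\ref{window}), there are $a,T>0$
with the following property. For all $p,q\in X$ and $t\ge T$, there are at least
$ae^{ht}\ge2$ points $z\in\Gamma q$ with $t<d(p,z)\le t+\epsilon$.

The front $W_t(p)$ in $X$ is a closed curve. For each of these points $z$, it contains
the point at time $t$ on a segment from $p$ to $z$. So it meets the closed $\epsilon$-ball
about~$z$. As there are at least two such balls, it also leaves the $2\epsilon$-ball
about $z$, and therefore has length at least $\epsilon$ inside that ball.
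Projecting to $\Sigma$, we see that the front has length at least $a\epsilon e^{ht}$
in the $2\epsilon$-ball about $q$. Since $\epsilon$ can be taken arbitrarily small,
Theorem~\ref{thma} follows.

Unfolding the integral over $B_t$ gives
$$
\int_{B_t}\wt\phi\,dA=\int_\Sigma\phi(q)\,N_t(p,q)\,dA(q).
$$
Hence Theorem~\ref{thmc} follows from the uniform convergence in Theorem~\ref{thmb}.\qed

\begin{rem}
Density is achieved by the minimising part of the front alone. Indeed, the points found
above lie on the metric circle $\{x\in X:d(p,x)=t\}$, so the projections of these circles
to $\Sigma$ become dense.
\end{rem}

\subsection{Application to optics}
\label{optics}
Consider a static spacetime $(\Sigma\times\R,\ g-f^2dt^2)$, where $\chi(\Sigma)<0$
and $f$ is a smooth positive function on $\Sigma$. Its light rays project to the geodesics
of the optical metric $f^{-2}g$, and $t$ is the arc length in this metric.
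A single flash emitted at $p$ at time zero is therefore seen at $q$ at the times
equal to the lengths of the optical geodesics from $p$ to $q$.

By Theorem~\ref{thmb}, the pauses between successive images tend to zero, uniformly in the
positions of the source and the observer. No arrangement of lenses on $\Sigma$ can make
the flash return in separate pulses indefinitely. An observer with any fixed time resolution
eventually receives an image in every interval that can be resolved.

\end{document}
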